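\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Ising surface tension is strictly convex]{The Ising surface tension is strictly convex at low temperature in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the surface tension of the nearest-neighbour Ising model on $\Z^d$, $d\ge3$, is strictly convex at all sufficiently low positive temperatures. Consequently, the Wulff crystal has a $C^1$ boundary: the edges and corners of the zero-temperature cube are rounded as soon as the temperature is positive. This answers, at low temperature, a long-standing question about equilibrium crystal shapes.
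\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}

Can a crystal in thermal equilibrium have a sharp edge? In the Ising model, a large droplet of one phase inside the other takes the Wulff shape determined by the surface tension $\tau$ \cite{DKS,Bod,CP}. At zero temperature this shape is a cube. At positive temperature its edges and corners are expected to be rounded \cite{RW}. In terms of $\tau$, extended to $\R^d$ by homogeneity, this is the statement that
\begin{equation}\label{eq:strict}
\tau(n+n')<\tau(n)+\tau(n')\qquad\text{for all linearly independent } n,n'\in\R^d .
\end{equation}
Equality would allow a flat interface to break up into hills and valleys at no cost. The strict inequality appears, as a sharp simplex inequality, in the work of Dobrushin and Shlosman \cite{DS}; see \cite{BIV} for a survey of the Wulff construction.

The non-strict inequality holds at every temperature \cite{MMR}. In two dimensions the interface is a line, and \eqref{eq:strict} is known below the critical temperature \cite{DKS,CIV}. In three dimensions the crystal has facets at low temperature \cite{BEF,Mir}, and Cerf and Kenyon \cite{CK} identified the shape of a corner in the limit of zero temperature. Neither result excludes edges at a fixed temperature. Strict convexity in every dimension was proved by Sheffield \cite{She} for height functions with convex nearest-neighbour potentials, and by Lammers and Tassy \cite{LT} for monotone Lipschitz models; see \cite{AGP} for recent work on sloped states of height functions. These proofs use gradient Gibbs measures. They do not apply to an Ising interface, which has overhangs and is surrounded by a fluctuating bulk. To our knowledge, \eqref{eq:strict} was not known for any $d\ge3$ at any positive temperature.

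Our starting point is a recent paper of Carvalho Corso \cite{CC}. There, convexity of the ground-state energy of one-dimensional fermions in the particle number is obtained by encoding configurations as height functions and averaging two of them with the discrete midpoint inequality of Klartag and Lehec \cite{KL}. We adopt this idea, with the slope of the interface in place of the particle number, and prove \eqref{eq:strict} at low temperature.

\subsection{Main result}

Write sites of $\Z^d$ as $x=(y,z)\in\Z^{d-1}\times\Z$ and put $Q_L=\{1,\dots,L\}^{d-1}$. For $u\in\R^{d-1}$, let $Z^u_{L,M}$ be the partition function of the nearest-neighbour Ising model at inverse temperature $\beta$ in $Q_L\times[-M,M]$, with boundary spins $+1$ where $z>u\cdot y$ and $-1$ elsewhere. Let $Z^+_{L,M}$ be the partition function with all boundary spins $+1$. By \cite{MMR}, the limit
\[
\theta(u)=\lim_{L\to\infty}\lim_{M\to\infty}L^{1-d}\log\frac{Z^+_{L,M}}{Z^u_{L,M}}
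\]
exists, and $\theta(u)=\tau(-u,1)$ for a convex, positively one-homogeneous function $\tau$ on $\R^d$ that is invariant under signed permutations of the coordinates. This function is the surface tension.

\begin{theorem}[Strict convexity of the surface tension]\label{thm:main}
For every $d\ge3$ there is $\beta_0(d)<\infty$ such that \eqref{eq:strict} holds whenever $\beta_0\le\beta<\infty$.
\end{theorem}

\begin{remark}[Range of temperatures]
The threshold $\beta_0$ does not depend on $n,n'$. The inequality is expected for all $\beta>\beta_c$. We use Peierls estimates, and the range $\beta_c<\beta<\beta_0$ remains open.
\end{remark}

\begin{remark}[Heights in the external field]
Since the interface is not a height function, we apply the midpoint inequality to the surface on which a weak external field $\pm\eps$ changes sign. If $\theta$ were affine on a segment, it would produce zigzag surfaces whose free energy per unit area is optimal up to $O(\eps^{3/5})$ (Section~\ref{sec:mid}). Crossing two such zigzags gains at least $c\eps^{1/2}$ (Section~\ref{sec:strict}), a contradiction.
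\end{remark}

\begin{remark}[Borrowed ideas]
That midpoint convexity follows from submodularity and invariance under vertical shifts is standard in discrete convex analysis \cite{Mur}. Sorting translates and gaining from crossings come from Aubry--Mather theory \cite{AL}. Lemma~\ref{lem:lattice} combines duplicate variables \cite{Leb} with the cluster swapping of \cite{She}. The approximation by cubes in Lemma~\ref{lem:confine} is in the spirit of \cite{Bod,CP}.
\end{remark}

\begin{corollary}[No edges and no corners]
For $\beta_0\le\beta<\infty$, the Wulff crystal $\mathcal W=\{x\in\R^d: x\cdot n\le\tau(n)\text{ for all }n\}$ has a $C^1$ boundary.
\end{corollary}

\begin{proof}
As $\tau(n)>0$ for $n\neq0$ \cite{LP}, $\mathcal W$ is a convex body with support function $\tau$. Two distinct outer unit normals $n,n'$ at a boundary point $x$ would be linearly independent and satisfy $\tau(n+n')\ge x\cdot(n+n')=\tau(n)+\tau(n')$. So every boundary point has exactly one supporting hyperplane.
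\end{proof}

\section{Midpoint convexity of the interface free energy}\label{sec:mid}

In this section we bound the free energy of a zigzag by that of its two slopes. Throughout, $\beta\ge\beta_0(d)$ is fixed and all slopes satisfy $|u|_\infty\le2$. Constants $C,c>0$ may depend on $d$ and $\beta$. We use the FKG and Griffiths inequalities freely \cite{FV}.

For $A\subset\Z^d$, let $s_A=2\cdot\mathbf 1_A-1$, and let $\partial A$ be the set of edges with exactly one endpoint in $A$. For a spin configuration $\sigma$, let $\partial\sigma$ be the set of edges whose endpoints disagree. For finite $\Lambda$, let $E(\Lambda)$ be the set of edges meeting $\Lambda$, and put
\[
Z_{\Lambda,\eps}(A)=\sum_{\sigma=s_A\text{ off }\Lambda}
\exp\big(-2\beta|\partial\sigma\cap E(\Lambda)|-2\eps|\{x\in\Lambda:\sigma_x\ne s_A(x)\}|\big).
\]
This is the Ising model in the field $\eps s_A$. We denote its Gibbs measure by $\mu^A_{\Lambda,\eps}$, write $+$ for $A=\Z^d$, and set
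\[
F_{\Lambda,\eps}(A)=\log Z_{\Lambda,\eps}(+)-\log Z_{\Lambda,\eps}(A).
\]
A height function $f:\Z^{d-1}\to\R$ is identified with the set $\{z>f(y)\}$.

Given $u\in\Q^{d-1}$, put $\lambda(y,z)=z-u\cdot y$ and $P_u=\{\lambda>0\}$. We say that $A$ \emph{has slope} $u$ if it agrees with $P_u$ outside some slab $\{|\lambda|\le R\}$ and is invariant under $\mathbb L_N=\{(y,u\cdot y):y\in N\Z^{d-1}\}$ for some $N$ with $Nu\in\Z^{d-1}$. For such sets we shall see that the limits
\[
F_{L,\eps}(A)=\lim_{M\to\infty}F_{Q_L\times[-M,M],\eps}(A),\qquad
e_\eps(A)=\lim_{L\to\infty}L^{1-d}F_{L,\eps}(A)
\]
exist. Finally, let $T_p(s)=\dist(s,p\Z)$. For $u^+,u^-\in\Q^{d-1}$ and an even integer $a>0$, define
\begin{equation}\label{eq:zig}
u=\frac{u^++u^-}2,\quad \delta=\frac{u^+-u^-}2,\quad
\begin{aligned}
f^1(y)&=u\cdot y+T_{2a}(\delta\cdot y)-a/2,\\
f^2(y)&=u\cdot y-T_{2a}(\delta\cdot y)+a/2.
\end{aligned}
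\end{equation}
These zigzags have slope $u$ and consist of pieces with gradients $u^\pm$.

\begin{theorem}[Upper bound for zigzags]\label{thm:upper}
For $0<\eps\le\eps_0(d,\beta)$,
\[
e_\eps(f^1)+e_\eps(f^2)\le\theta(u^+)+\theta(u^-)+2\eps^{3/5}.
\]
\end{theorem}

\subsection{Fields and height functions}

We begin with the lattice inequality for Ising partition functions. Its remainder term will be needed in Section~\ref{sec:strict}. On a finite graph, for a field $g$ with values in $[-\infty,\infty]$, put
\[
\cZ(g)=\sum_\sigma\exp\Big(-2\beta|\partial\sigma|-2\sum_{x:\,\sigma_xg_x<0}|g_x|\Big).
\]
Let $\sigma,\sigma'$ be independent samples for two fields $g,g'$. Independently, \emph{open} each edge with probability $\tanh2\beta$. Independently again, \emph{mark} each vertex at which both fields are finite with probability $\tanh|g_x-g'_x|$. For a vertex set $W$, let $\mathcal E_W$ be the event that a path of open edges inside $W\cap\{\sigma\ne\sigma'\}$ joins a marked vertex with $g>g'$ to a marked vertex with $g<g'$.

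\begin{lemma}[Lattice inequality with remainder]\label{lem:lattice}
For any, possibly empty, family of disjoint vertex sets $W$ on which $g,g'$ are finite,
\[
\log\frac{\cZ(g\vee g')\,\cZ(g\wedge g')}{\cZ(g)\,\cZ(g')}\ge\sum_W\PP(\mathcal E_W).
\]
\end{lemma}

\begin{proof}
By a limit we may take $g,g'$ finite. Put $S=(\sigma+\sigma')/2$, $D=(\sigma-\sigma')/2$ and $h=g-g'$. Up to a constant factor, the pair has weight
\[
\exp\Big(2\beta\sum_{xx'}(S_xS_{x'}+D_xD_{x'})+\sum_x(g_x+g_x')S_x+\sum_xh_xD_x\Big).
\]
Passing to $(g\vee g',g\wedge g')$ only replaces $h$ by $|h|$. Given $S$, the variable $D$ is an Ising model on $\{S=0\}=\{\sigma\neq\sigma'\}$ with coupling $2\beta$ and field $h$. Call its partition function $Z_S(h)$. The ratio in the statement is then $\EE[Z_S(|h|)/Z_S(h)]$.

Consider the random-cluster representation of $Z_S(|h|)$ with a ghost vertex. The quotient $Z_S(h)/Z_S(|h|)$ is the probability that no cluster of lattice edges has ghost edges at sites with both signs of $h$. This event is decreasing. The random-cluster measure dominates the product measure in which an edge of coupling $J$ is open with probability $\tanh J$ \cite[Theorem 3.21]{Gri}. Hence
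\[
Z_S(h)/Z_S(|h|)\le\prod_W\big(1-\PP(\mathcal E_W\mid S)\big)\le\exp\Big(-\sum_W\PP(\mathcal E_W\mid S)\Big),
\]
and Jensen's inequality concludes.
\end{proof}

\begin{lemma}[Basic properties]\label{lem:basic}
Dropping the indices that are fixed, we have:
\begin{enumerate}[label=(\roman*)]
\item $F(A\cup B)+F(A\cap B)\le F(A)+F(B)$, and $F\ge0$.
\item $\partial_\eps F_{\Lambda,\eps}(A)=\sum_{x\in\Lambda}m_x$, where $m_x=\mu^+(\sigma_x)-s_A(x)\mu^A(\sigma_x)\ge0$.
\item If $\Lambda'\subset\Lambda$, then $F_\Lambda(A)\le F_{\Lambda'}(A)+2\beta|\partial A\cap(E(\Lambda)\setminus E(\Lambda'))|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:lattice}, with boundary spins viewed as infinite fields. Taking $B=A^c$ and using spin-flip symmetry gives $F\ge0$. The formula in (ii) is a computation, and $m_x\geq 0$ because $|\mu^A(\sigma_x)|\le\mu^+(\sigma_x)$ by FKG. The same holds for site-dependent field strengths. Increasing them to $\infty$ on $\Lambda\setminus\Lambda'$ gives (iii).
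\end{proof}

By (iii), $F_{L,\eps}$ is well defined on height functions and on sets with a slope, and it is invariant under vertical integer shifts. Let $\Lambda_{L,H}=\{y\in Q_L,\ |\lambda|\le H\}$. Suppose that $A$ has slope $u$ and period $N$, and that the $\mathbb L_N$-translates of a finite set $\Lambda$ are disjoint and non-adjacent. Let $b$ count, modulo $\mathbb L_N$, the edges of $\partial A$ that meet none of them. Since $F$ is additive over non-adjacent domains, (iii) gives, for large $H$,
\begin{equation}\label{eq:tile}
\limsup_{L\to\infty}L^{1-d}F_{L,\eps}(A)\le\limsup_{L\to\infty}L^{1-d}F_{\Lambda_{L,H},\eps}(A)\le N^{1-d}\big(F_{\Lambda,\eps}(A)+2\beta b\big).
\end{equation}
Taking for $\Lambda$ large boxes and their translates, we see that $e_\eps(A)$ exists, is invariant under translations of $A$, and satisfies
\begin{equation}\label{eq:slab}
e_\eps(A)=\lim_{H\to\infty}\limsup_{L\to\infty}L^{1-d}F_{\Lambda_{L,H},\eps}(A).
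\end{equation}
Conversely, let $A$ be any set that agrees with $P_u$ outside $\{|\lambda|\le R\}$, and let $H\ge R+3$. By (ii) and (iii), as $L\to\infty$,
\begin{equation}\label{eq:lower}
F_{\Lambda_{L,H},\eps}(A)\ge F_{\Lambda_{L,H},0}(A)\ge F_{L,0}(A)\ge\theta(u)L^{d-1}-o(L^{d-1}).
\end{equation}
The last step holds because at zero field $A$ enters only through the boundary condition, which differs from that of $P_u$ at $O(RL^{d-2})$ sites.

\begin{lemma}[Midpoint inequality]\label{lem:mid}
For height functions $\varphi,\psi$ and an integer $p\ge1$,
\[
F_{L,\eps}(\varphi+T_p(\psi))+F_{L,\eps}(\varphi-T_p(\psi))\le F_{L,\eps}(\varphi+\psi)+F_{L,\eps}(\varphi-\psi).
\]
\end{lemma}

For $p=1$ and integer-valued $\varphi\pm\psi$, the heights on the left are $\lceil\varphi\rceil$ and $\lfloor\varphi\rfloor$. These are the upper and lower averaged heights of \cite{CC}.

\begin{proof}
Call the right-hand side $G(\psi)$. Lemma~\ref{lem:basic}(i) gives $G(|\psi|)\le G(\psi)$. Applying it to $\varphi+\psi$ and $\varphi+p-\psi$, and using vertical shifts, gives $G(\min\{\psi,p-\psi\})\le G(\psi)$. Only finitely many values of $\psi$ matter, and finitely many alternations of these two maps turn them into $T_p(\psi)$.
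\end{proof}

Averaging many translates instead of two shows that planes are optimal.

\begin{lemma}[Optimality of planes]\label{lem:flat}
If $A$ has slope $u$, then $e_\eps(P_u)\le e_\eps(A)$.
\end{lemma}

\begin{proof}
Let the integers $N,R$ be as in the definition of the slope, and let $J>2R$ be an integer. Consider the $JN^{d-1}$ translates $A+t$ with $t\in\Z^d/\mathbb L_N$ and $0\le\lambda(t)<J$. The number of them containing $x$ is
\[
\nu(x)=\#\{w\in A/\mathbb L_N:\lambda(x)-J<\lambda(w)\le\lambda(x)\}.
\]
Repeatedly replacing two sets by their union and intersection sorts the family into the nested sets $\{\nu\ge k\}$. By Lemma~\ref{lem:basic}(i),
\[
\sum_{k=1}^{JN^{d-1}}e_\eps(\{\nu\ge k\})\le JN^{d-1}e_\eps(A).
\]
Now $\nu$ depends only on $\lambda(x)$. It is non-decreasing for $\lambda<J-R$, and it is at least $(J-2R)N^{d-1}$ for $\lambda\ge J-R$. So for $k\le(J-2R)N^{d-1}$ the set $\{\nu\ge k\}$ is a half-space $\{\lambda>\text{const}\}$. This is a lattice translate of $P_u$, because $\lambda(\Z^d)$ is a discrete group. Dropping the other terms gives $(J-2R)e_\eps(P_u)\le Je_\eps(A)$, and we let $J\to\infty$.
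\end{proof}

\subsection{Proof of the upper bound for zigzags}

Call two edges adjacent if their midpoints are at $\ell^\infty$-distance at most $1$. The \emph{contours} of $\sigma$ are the connected components of $\partial\sigma$. There are at most $C_d^k$ connected sets of $k$ edges containing a given edge. A finite contour $\gamma$ is the edge boundary of a finite set $\Int\gamma$, with $|\Int\gamma|\le|\gamma|^2$. For the boundary conditions used below, $\Int\gamma\subset\Lambda$. To \emph{erase} $\gamma$ is to flip the spins in $\Int\gamma$, which leaves the other contours unchanged.

\begin{lemma}[Cost of confinement]\label{lem:confine}
For rational $u$ and $0<\eps\le\eps_0(d,\beta)$, we have $e_\eps(P_u)\le\theta(u)+\eps^{3/5}$.
\end{lemma}

\begin{proof}
Let $r=\lceil\eps^{-1/3}\rceil$, and let $N_0$ be a common denominator of the entries of $u$. Take $\Lambda=Q_L\times(-M,M]$ with $L,M$ multiples of $rN_0$. We choose $L$ large, and then $M$ so large that $F_{\Lambda,0}(P_u)\le F_{L,0}(P_u)+1$.

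A configuration equal to $s_{P_u}$ off $\Lambda$ has exactly one infinite contour $\Gamma$. Write $|\Gamma|$ for the number of its edges in $E(\Lambda)$, and $s_\Gamma$ for the configuration whose only contour is $\Gamma$. Let $V(\Gamma)$ be the set of endpoints of the edges in or adjacent to $\Gamma$. The configurations with infinite contour $\Gamma$ are the products $s_\Gamma\tilde\sigma$ with $\tilde\sigma=+1$ on $V(\Gamma)$ and off $\Lambda$. Thus
\[
e^{-F_{\Lambda,0}(P_u)}=\sum_\Gamma w(\Gamma),\qquad w(\Gamma)=e^{-2\beta|\Gamma|}\mu^+_{\Lambda,0}\big(\sigma=+1\text{ on }V(\Gamma)\big).
\]
By FKG, the probability in $w(\Gamma)$ can only increase when a positive field is added. Hence every $A$ that agrees with $P_u$ off $\Lambda$ satisfies
\begin{equation}\label{eq:fieldon}
e^{-F_{\Lambda,\eps}(A)}\ge\sum_\Gamma w(\Gamma)\,e^{-2\eps|\{s_A\ne s_\Gamma\}|}.
\end{equation}

The part $\Gamma^*$ of $\Gamma$ lying within distance $2$ of $Q_L\times\Z$ is connected, contains a fixed edge, and has at most $|\Gamma|+CL^{d-2}$ edges. Also $w(\Gamma)\le e^{-2\beta|\Gamma|}$, while $\sum_\Gamma w(\Gamma)\ge e^{-2\beta|\partial P_u\cap E(\Lambda)|}$. So for large $\beta_0$ the contours with $|\Gamma|\le CL^{d-1}$ carry at least half of the total weight. We keep only these.

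Split $\Lambda$ into cubes of side $r$. Let $A(\Gamma)$ agree with $P_u$ off $\Lambda$, and consist inside $\Lambda$ of the cubes on which $s_\Gamma=+1$ at half of the sites or more. In a box with sides at most $2r$, the smaller of a set and its complement has at most $Cr$ times as many sites as there are edges between the two. This has two consequences. First,
\[
|\{s_{A(\Gamma)}\ne s_\Gamma\}|\le CrL^{d-1}.
\]
Second, two adjacent cubes of which exactly one lies in $A(\Gamma)$ contain at least $cr^{d-1}$ edges of $\Gamma$. So there are at most $k=\lceil C(L/r)^{d-1}\rceil$ such pairs, and they determine $A(\Gamma)$ up to two choices.

To count the possible lists of pairs, pick one edge of $\Gamma$ in each pair. Order these edges along a walk through $\Gamma^*$ of length at most $2|\Gamma^*|$. The successive displacements have total $\ell^1$-length at most $\ell=\lceil CL^{d-1}\rceil$. The number of possible sets $A(\Gamma)$ is therefore at most
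\[
C^k\binom{\ell+dk}{dk}\le\exp\big(CL^{d-1}r^{1-d}\log r\big).
\]
By \eqref{eq:fieldon} and the pigeonhole principle, one of these sets $A$ satisfies
\[
F_{\Lambda,\eps}(A)\le F_{L,0}(P_u)+2+C\big(\eps r+r^{1-d}\log r\big)L^{d-1}.
\]
Repeat $A\cap\Lambda$ periodically along $\mathbb L_{L+N_0}$, keeping $P_u$ outside the translates of $\Lambda$. Apply Lemma~\ref{lem:flat} and \eqref{eq:tile}, where $b=O(N_0L^{d-2})$, and let $L\to\infty$. As $d\ge3$, we obtain $e_\eps(P_u)\le\theta(u)+C\eps^{2/3}\log(1/\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Lemma~\ref{lem:mid} with $\varphi=u\cdot y$, $\psi=\delta\cdot y$ and $p=2a$, and shift vertically by $\mp a/2$. This gives $e_\eps(f^1)+e_\eps(f^2)\le e_\eps(P_{u^+})+e_\eps(P_{u^-})$. Now use Lemma~\ref{lem:confine}.
\end{proof}

\section{From convexity to strict convexity}\label{sec:strict}

Theorem~\ref{thm:main} will follow by comparing Theorem~\ref{thm:upper} with the next bound.

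\begin{theorem}[Lower bound for zigzags]\label{thm:lower}
Let $\delta_0>0$ and $0<\eps\le\eps_1(d,\beta,\delta_0)$. If $a=2\lceil\eps^{-1/2}\rceil$ and the first component of $\delta$ in \eqref{eq:zig} satisfies $\delta_1\ge\delta_0$, then
\[
e_\eps(f^1)+e_\eps(f^2)>2\theta(u)+3\eps^{3/5}.
\]
\end{theorem}

We argue by contradiction and assume the opposite inequality until Theorem~\ref{thm:lower} is proved. Constants may now also depend on $\delta_0$, and $o(1)$ denotes quantities that vanish as $\eps\to0$, uniformly in the other parameters. Let $K=8/\delta_0+12$.

By \eqref{eq:slab}, we can fix $H\ge4Ka$ such that $\Lambda=\Lambda_{L,H}$ satisfies, for all large $L$,
\begin{equation}\label{eq:assume}
F_{\Lambda,\eps}(f^1)+F_{\Lambda,\eps}(f^2)\le\big(2\theta(u)+4\eps^{3/5}\big)L^{d-1}.
\end{equation}
By \eqref{eq:lower} and Lemma~\ref{lem:basic}(ii), there is $\eps'\in[\eps/2,\eps]$ at which the quantities $m^i_x$ associated with $f^i$ satisfy
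\begin{equation}\label{eq:deficit}
\sum_{x\in\Lambda}(m^1_x+m^2_x)\le C\eps^{-2/5}L^{d-1}=o(1)\,aL^{d-1}.
\end{equation}
Moreover, \eqref{eq:assume} remains true at $\eps'$. From now on all measures are taken in $\Lambda$ at field strength $\eps'$. We let $\sigma^1,\sigma^2$ be independent samples of $\mu^{f^1},\mu^{f^2}$.

\subsection{Locating the interfaces}

Call a contour \emph{short} if it has fewer than $a$ edges, and \emph{long} otherwise. Let $\bar\sigma$ be obtained from $\sigma$ by erasing all short contours. For distinct $\gamma_1,\dots,\gamma_k$ we have the Peierls bounds
\begin{align}
\mu^+(\gamma_1,\dots,\gamma_k\text{ are contours})&\le e^{-2\beta\sum_j|\gamma_j|},\label{eq:P1}\\
\PP(\gamma_1,\dots,\gamma_k\text{ are short contours of }\sigma^i\mid\bar\sigma^i)&\le e^{-\beta\sum_j|\gamma_j|}.\label{eq:P2}
\end{align}
Both follow by erasing the contours. In \eqref{eq:P1} this leaves a ferromagnet in which the edges of the $\gamma_j$ are forced to agree and some fields are reversed. Its partition function does not decrease when the fields are made positive again. In \eqref{eq:P2}, the field energy changes by at most $2\eps\sum_j|\gamma_j|^2\le\beta\sum_j|\gamma_j|$.

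Put $q=10^{-3}$. For large $\beta_0$, these bounds give $\mu^+(\sigma_x=-1)\le q$ and $\PP(\sigma^i_x\ne\bar\sigma^i_x)\le q$. Therefore
\begin{equation}\label{eq:side}
\PP\big(\bar\sigma^i_x\ne s_{f^i}(x)\big)\le2q+m^i_x/2 .
\end{equation}
Call an edge \emph{far} for copy $i$ if its vertical distance from the graph of $f^i$ is at least $a/8$.

\begin{lemma}[Area of the long contours]\label{lem:area}
The expected number of edges of long contours of $\sigma^i$ in $\Sigma=\{y\in Q_L,\ |\lambda|\le2Ka\}$ is at most $CL^{d-1}$. The expected number of far ones is $o(1)L^{d-1}$.
\end{lemma}

\begin{proof}
Only $CL^{d-1}$ of these edges cross the graph of $f^i$. By spin-flip symmetry it suffices to treat the edges above it.

For $h\ge0$, let $U=\{z>f^i(y)+h\}$, and let $\mathcal H_h$ be the entropy of the law of $\sigma^i|_U$ relative to the restriction of $\mu^+$ to $U$. Given the spins off $U$, the two measures differ only in their boundary conditions. Couple them so that $\sigma^i\le\sigma^+$. By convexity of relative entropy, $\mathcal H_h$ is at most $4\beta$ times the expected number of edges from $U\cap\Lambda$ to a site off $U$ where $\sigma^i\neq\sigma^+$. Thus $\mathcal H_0\le CL^{d-1}$. A site $x\in\Lambda$ above the graph disagrees with probability $m^i_x/2$, and a site off $\Lambda$ above the graph never does. So by \eqref{eq:deficit} there is an integer $h\in[a/32,a/16]$ with $\mathcal H_h=o(1)L^{d-1}$.

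For this $h$, consider the connected components of the set of disagreeing edges inside $U$. Let $X$ count the edges in $\Sigma$ whose component has at least $ca$ edges. For small $c$, this includes every far edge in $\Sigma$ of a long contour above the graph. Under $\mu^+$, $X$ is at most the total size of the contours that meet $\Sigma$ and have at least $ca$ edges. Expanding the product over these contours and using \eqref{eq:P1},
\[
\log\mu^+(e^X)\le\sum_\gamma e^{(1-2\beta)|\gamma|}\le CaL^{d-1}e^{-ca}.
\]
The entropy inequality $\EE X\le\mathcal H_h+\log\mu^+(e^X)$ proves the second claim.

For the first claim take $h=0$, and let $X$ also count the edges whose component comes within distance $2$ of $U^c$. Then $X$ includes every edge of a long contour in $U\cap\Sigma$, and the same computation gives $\log\mu^+(e^X)\le CL^{d-1}$.
\end{proof}

\subsection{Crossing two interfaces}

We apply Lemma~\ref{lem:lattice} in two-dimensional windows, each containing one crossing of the zigzags. Fix $(y_2,\dots,y_{d-1})$, which defines a plane with coordinates $(y_1,z)$, and fix $j\in\Z$. The corresponding \emph{window} is the rectangle $W=I\times I'$, where $I$ is the set of $y_1$ with $2ja<\delta\cdot y<(2j+1)a$. The interval $I'$ has length $Ka$ and is centred at the height $u\cdot y$ over the midpoint of $I$. We trim $W$ so that it splits into $3\times3$ \emph{blocks}.

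Let $W^+$ be $W$ enlarged by $a$ in the directions $e_1,e_d$ and by $1$ in the other directions. We keep the windows with $W^+\subset\Sigma$. They are disjoint, there are at least $cL^{d-1}/a$ of them, and the sets $W^+$ have bounded overlap. By Lemma~\ref{lem:area}, \eqref{eq:deficit} and Markov's inequality, at least half of the windows are \emph{good}, meaning that for $i=1,2$
\begin{equation}\label{eq:good}
\begin{gathered}
\EE\#\{\text{edges of long contours of $\sigma^i$ in }W^+\}\le Ca,\\
\EE\#\{\text{far ones among them}\}=o(1)a,\qquad\sum_{x\in W^+}m^i_x=o(1)a^2 .
\end{gathered}
\end{equation}

Let $t$ be uniform in $\{3ke_1+3k'e_d:0\le k,k'\le a/200\}$ and independent of the spins. We translate the second copy by $t$, together with its domain and field, and keep the names $\sigma^2,f^2$. This changes $f^2$ by less than $a/16$. Let $g^i$ be the field of copy $i$, which equals $\eps's_{f^i}$ in its domain and $\infty\cdot s_{f^i}$ outside.

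\begin{lemma}[Crossing estimate]\label{lem:window}
For every good window, $\PP(\mathcal E_W)\ge c$. Here $\mathcal E_W$ refers to $g^1,g^2$, and the probability includes the choice of $t$.
\end{lemma}

\begin{proof}
\emph{Step 1: Comparison with independent percolation.}
Call a block \emph{solid} if $\sigma^1\ne\sigma^2$ at its nine sites and the eighteen edges leaving these sites in the directions $e_1,e_d$ are open. A nearest-neighbour path of solid blocks is connected by open edges in $W\cap\{\sigma^1\ne\sigma^2\}$. Call a block \emph{favourable} if, on its neighbours off the plane of $W$, $\sigma^1$ is constant and $\sigma^2$ is the opposite constant.

Condition on all spins outside a block and on the edges of the other blocks. Then the block is solid with probability at least some $c_0>0$. If it is favourable, this probability is at least $1-\eta$, where $\eta\to0$ as $\beta\to\infty$. Indeed, suppose the neighbours off the plane are $+1$. Changing a nonempty subset $B$ of an all-plus block to $-1$ creates at least $2|B|$ disagreeing edges off the plane, and removes at most $2|B|$ on the rim. If $B$ is not the whole block, it also creates one inside the block. If it is, only $12$ are removed. So the energy increases by at least $2\beta-18\eps$.

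We may assume $c_0\le1-\eta$. Let $U_b$ be independent uniform variables on $[0,1]$, independent of everything else. Call $b$ \emph{passable} if $U_b\le c_0$, or if $b$ is favourable and $U_b\le1-\eta$. Given $t$ and the spins off the plane, the solid blocks stochastically dominate the passable ones.

\emph{Step 2: Defects.}
Two blocks \emph{touch} if they are neighbours horizontally, vertically or diagonally. We use $*$-paths and $*$-connected sets in this sense, and measure distances between blocks in the $\ell^\infty$ metric of the block lattice. Let $\hat b$ be the set of sites within $\ell^\infty$-distance $1$ of the block $b$. Let $\cK^i$ be the set of blocks of $W$ such that $\bar\sigma^i$ is not constant on $\hat b$. Off $\cK^i$ the value $\bar\sigma^i(b)$ is defined, and it agrees on touching blocks.

A \emph{band block} is a block outside $\cK^1\cup\cK^2$ with $\bar\sigma^1(b)\ne\bar\sigma^2(b)$. A \emph{defect} is a block with $U_b>1-\eta$, or with $\sigma^i\ne\bar\sigma^i$ somewhere on $\hat b$ for some $i$. A band block that is not a defect is passable. For large $\beta_0$ and every set $B$ of blocks,
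\begin{equation}\label{eq:defect}
\PP(\text{all blocks of $B$ are defects}\mid t,\bar\sigma^1,\bar\sigma^2)\le q^{|B|}.
\end{equation}
To see this, note that one of the three causes accounts for a subset $B'$ with $|B'|\ge|B|/3$. For the variables $U_b$, this has probability $\eta^{|B'|}$. For copy $i$, let $Y$ be the total size of its short contours whose interior meets some $\hat b$, $b\in B'$. Every line in the direction $e_2$ through the interior of a contour contains one of its edges, and such a line meets at most four sets $\hat b$. So $Y\ge|B'|/4$. By \eqref{eq:P2}, the conditional expectation of $e^{\beta Y/2}$ is at most $e^{|B'|}$. The probability is thus at most $e^{(1-\beta/8)|B'|}$, and summing over $B'$ gives \eqref{eq:defect}.

\emph{Step 3: A likely event.}
The left and right \emph{cores} consist of the blocks in
\[
W\cap\{|\lambda|\le a/8,\ \delta\cdot y-2ja\le a/8\}\quad\text{and}\quad W\cap\{|\lambda|\le a/8,\ \delta\cdot y-2ja\ge7a/8\}.
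\]
Each has between $ca^2$ and $Ca^2$ blocks. The left core lies above $f^1$ and below $f^2$, and the right core lies above $f^2$ and below $f^1$. All these vertical distances are at least $3a/16$.

Choose independently and uniformly a block $b^1$ in the left core, a block $b^2$ in the right core, and one row of blocks in each of the top and bottom quarters of $W$. The \emph{upper route} goes from $b^1$ up to the top row, along it, and down to $b^2$. The \emph{lower route} uses the bottom row in the same way. The \emph{upper arm} of copy $i$ is the part of the upper route formed by the column of $b^i$ and the top row. Its \emph{lower arm} is the part of the lower route formed by the column of $b^{3-i}$ and the bottom row. Each route is the union of two arms. The upper arm of copy $i$ lies at least $3a/16$ above $f^i$, and its lower arm at least $3a/16$ below. A given block lies on a given arm with probability at most $C/a$.

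For constants $\rho\ge2$ and $k$ to be chosen, let $\mathcal R=\{b\in\cK^1:\dist(b,\cK^2)\le\rho\}$, and consider the following events.
\begin{enumerate}[label=(\alph*)]
\item Every $*$-connected set of defects has fewer than $a/1000$ blocks.
\item For $i=1,2$, no $*$-connected set of defects meets the column of $b^i$ both weakly above and weakly below $b^i$.
\item For $i=1,2$, no block of an arm of copy $i$ lies in $\cK^i$ or starts a $*$-path of defects that touches $\cK^i$. Moreover, $\bar\sigma^i=+1$ on the upper arm and $\bar\sigma^i=-1$ on the lower arm.
\item No $*$-path of defects touches both $\cK^1\setminus\mathcal R$ and $\cK^2$.
\item $|\mathcal R|\le k$.
\end{enumerate}
By \eqref{eq:defect}, (a) fails with probability $o(1)$, and (b) with probability at most $2\sum_{n\ge1}n(22q)^n<0.05$. Also by \eqref{eq:defect}, given $t,\bar\sigma^1,\bar\sigma^2$, two blocks at distance $n$ are linked by a $*$-path of defects with probability at most $C2^{-n}$.

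On (a), the first condition in (c) can fail only through a block of $\cK^i$ whose set $\hat b$ contains a far edge of a long contour. By \eqref{eq:good}, this has probability at most $(C/a)\cdot o(1)a$. When the first condition holds, $\bar\sigma^i$ is constant on each arm, so its sign need only be checked at $b^1$ and $b^2$. By \eqref{eq:side} and \eqref{eq:good}, one of these four checks fails with probability at most $8q+o(1)$.

For (d) and (e), we use the independence of the copies and average over the at least $ca^2$ values of $t$. By \eqref{eq:good}, for every displacement $v$,
\[
\EE\,\#\{b\in\cK^1:b+v\in\cK^2\}\le\frac{(Ca)^2}{ca^2}\le C .
\]
So (d) fails with probability at most $C\sum_{|v|>\rho}2^{-|v|}$, which is below $0.1$ for a large constant $\rho$. Next, $\EE|\mathcal R|\le C\rho^2$, so (e) fails with probability below $0.1$ for a large constant $k$.

Thus (a)--(e) hold together with probability at least $1/2$. They are preserved when the $U_b$ are lowered, and $\mathcal R$ does not depend on the $U_b$. By Harris' inequality in these variables, with probability at least $c_0^k/2$ the events (a)--(e) hold and all blocks of $\mathcal R$ are passable.

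\emph{Step 4: On this event, a passable path joins $b^1$ to $b^2$.}
Suppose not. By planar duality, there is a $*$-connected set $S$ of impassable blocks that meets every path from $b^1$ to $b^2$ in $W$. In particular, it meets both routes. It avoids $\mathcal R$, so it contains no block of $\cK^1\cap\cK^2$, and its blocks in $\cK^1$ do not touch its blocks in $\cK^2$.

The band blocks of $S$ are defects. By (d), a $*$-component of these blocks touches at most one of $S\cap\cK^1$ and $S\cap\cK^2$. Say that $b\in S$ has \emph{type} $i$ if $b\in\cK^i$, or if $b$ lies in such a component touching $S\cap\cK^i$. Define
\[
\kappa(b)=\begin{cases}\bar\sigma^{3-i}(b)&\text{if $b$ has type $i$},\\ \tfrac12\big(\bar\sigma^1(b)+\bar\sigma^2(b)\big)&\text{if $b$ has no type.}\end{cases}
\]
Then $\kappa$ agrees on touching blocks of $S$. This is clear if both have the same type or neither has a type, and blocks of different types do not touch. If $b$ has type $i$ and touches a block $b'$ without type, then $b'$ is not a band block, since otherwise it would have type $i$. Hence $\kappa(b')=\bar\sigma^{3-i}(b')=\kappa(b)$.

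So $\kappa$ is constant on $S$. A block of $S$ on the lower route lies on the lower arm of some copy $i$. By (c), it is not of type $i$ and has $\bar\sigma^i=-1$, so $\kappa\le0$. The upper route gives $\kappa\ge0$ in the same way. Therefore $\kappa=0$, and $S$ consists of defects. By (a), $S$ can then meet both routes only near $b^1$ or near $b^2$, which contradicts (b).

\emph{Step 5: Conclusion.}
By Step 1, $b^1$ and $b^2$ are joined by solid blocks with probability at least $c$. Let $n_1,n_2$ be the numbers of blocks that a solid cluster has in the two cores. Summing over clusters, $\EE\sum n_1n_2\ge ca^4$. On the other hand, $\sum n_1n_2\le Ca^2\max\min\{n_1,n_2\}\le Ca^4$, where the maximum is over clusters. So with probability at least $c$, some cluster has at least $ca^2\ge c/\eps$ sites in each core. We have $g^1-g^2=2\eps'$ on the left core and $g^1-g^2=-2\eps'$ on the right core. Each of these sites is marked independently with probability at least $\tanh\eps$, and the lemma follows.
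\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:lattice} to $g^1,g^2$ and the good windows. As the graph, take a box that contains $\Lambda$, all $\Lambda+t$ and their neighbours, and whose base exceeds $Q_L$ by $O(a)$. By Lemma~\ref{lem:window}, for some value of $t$,
\begin{equation}\label{eq:gain}
\log\frac{\cZ(g^1\vee g^2)\,\cZ(g^1\wedge g^2)}{\cZ(g^1)\,\cZ(g^2)}\ge\frac{cL^{d-1}}a\ge c\,\eps^{1/2}L^{d-1}.
\end{equation}

The translation by $t$ moves the slab $\{|\lambda|\le H\}$ up or down, and both zigzags lie well inside both slabs. Hence, apart from $O(aHL^{d-2})$ sites near the lateral boundary, $g^1\vee g^2$ and $g^1\wedge g^2$ are the fields associated with the heights $f^1\wedge f^2$ and $f^1\vee f^2$. One of them has domain $\Lambda$, and the other has domain $\Lambda+t$. Changing the field at one site changes $\log\cZ$ by at most $C$, and $Z_{\Lambda,\eps'}(+)=Z_{\Lambda+t,\eps'}(+)$.

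Up to $O(aHL^{d-2})$, the left-hand side of \eqref{eq:gain} is therefore the sum of the free energies of $f^1$ and $f^2$ minus the sum of those of $f^1\wedge f^2$ and $f^1\vee f^2$. By \eqref{eq:assume} and \eqref{eq:lower}, it is at most $5\eps^{3/5}L^{d-1}$ for large $L$. This contradicts \eqref{eq:gain} when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\tau(n+n')=\tau(n)+\tau(n')$ with $n,n'$ linearly independent. Then $\tau$ is linear on the cone they span. By symmetry, we may assume that the last coordinate of $n+n'$ is positive and of maximal modulus. Intersecting the cone with the hyperplane on which the last coordinate equals $1$, we find a nontrivial segment in $[-3/2,3/2]^{d-1}$ on which $\theta$ is affine. After permuting coordinates, the first coordinates of its endpoints differ by some $4\delta_0>0$.

For small $\eps$, choose rational $u^\pm$ within distance $\eps$ of the endpoints, labelled so that $\delta_1\ge\delta_0$. Since $\theta$ is convex, it is locally Lipschitz, and so $\theta(u^+)+\theta(u^-)\le2\theta(u)+C\eps$. Theorems~\ref{thm:upper} and~\ref{thm:lower} now give
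\[
2\theta(u)+3\eps^{3/5}<e_\eps(f^1)+e_\eps(f^2)\le2\theta(u)+2\eps^{3/5}+C\eps,
\]
which is false for small $\eps$. Every condition imposed on $\beta_0$ involved only $d$.
\end{proof}

\section*{AI disclosure}
This paper was produced by an AI system and has not been refereed.

\end{document}
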